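\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PU}{{\rm PU}}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\rmax}{rmax}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Torsion growth and ergodic dimension]{Torsion growth and ergodic dimension of complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
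We apply complex Morse theory to two asymptotic invariants of lattices in $\PU(n,1)$. For cocompact arithmetic lattices of the simplest type, we prove that the torsion in homology grows subexponentially in every degree, the limit being taken over the directed set of all finite index subgroups. This confirms L\"uck's conjecture on torsion growth for all profinitely cofinal towers of these lattices. We also determine the ergodic dimension of every lattice in $\PU(n,1)$: it is equal to $n$.
\end{abstract}

\maketitle

\section{Introduction}

The rational homology of large finite covers of a closed manifold $X$ is well understood. If $(X_i)$ is a tower of regular covers of degrees $d_i$ whose fundamental groups intersect trivially, then $b_j(X_i)/d_i$ converges to the $j$-th $\ell^2$-Betti number of $X$ \cite{Luc-94}. Much less is known about torsion. L\"uck \cite{Luc-13} conjectured that
\begin{equation}\label{eq:conj}
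\lim_{i\to\infty}\frac{\log|\tors H_j(X_i;\Z)|}{d_i}=0
\end{equation}
whenever $X$ is aspherical and $\dim X\neq 2j+1$. Bergeron and Venkatesh \cite{BV} made a related conjecture for congruence covers of arithmetic manifolds, which for ball quotients also predicts \eqref{eq:conj}. L\"uck's conjecture fails for some aspherical manifolds \cite{AOS-21}, but it is open for locally symmetric ones.

The known vanishing results for lattices rely on higher rank. They concern degree one \cite{AGN,Slu}, or low degrees for non-uniform lattices \cite{ABFG}. For closed negatively curved manifolds of dimension at least $4$ there is an upper bound on $\log|\tors H_j|$ which is linear in the volume \cite{BGS}. The dimension of homology modulo $p$ is more accessible. Its growth, as a limit over the directed set of all finite covers, was studied in \cite{AOS-24} and was recently computed by Chen \cite{Che} for many real hyperbolic manifolds. This controls the number of generators of the torsion subgroup, but not its order. To our knowledge, the corresponding limit for the order has not been determined for any closed negatively curved manifold of dimension at least $3$.

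We approach this problem with an idea of Llosa Isenrich and Py. They used holomorphic $1$-forms with isolated zeros to construct subgroups of hyperbolic groups with exotic finiteness properties \cite{LP1}. They then observed in \cite{LP2} that such a form gives a whole circle of good characters, and hence a homomorphism onto $\Z^2$ whose kernel has strong finiteness properties. A homomorphism onto $\Z$ is enough to bound Betti numbers, but it is compatible with exponential torsion growth. We shall see that the second factor of $\Z^2$ rules this out.

\begin{theorem}\label{thm:lattice}
Let $\Gamma<\PU(n,1)$ be a cocompact arithmetic lattice having a finite index subgroup with positive first Betti number, for instance one of the simplest type. Let $E$ be a $\Z\Gamma$-module which is free of finite rank over $\Z$. For every $\varepsilon>0$ there is a finite index subgroup $\Gamma_\varepsilon<\Gamma$ such that
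\[
\log|\tors H_j(\Gamma';E)|\le \varepsilon\,[\Gamma:\Gamma']
\]
for every finite index subgroup $\Gamma'<\Gamma_\varepsilon$ and every $j\geq 0$.
\end{theorem}

In particular, \eqref{eq:conj} holds in all degrees for every tower which is cofinal among the finite covers. Theorem~\ref{thm:lattice} follows from an explicit estimate, which requires neither asphericity nor regularity of the covers. For a finite index subgroup $L<\Z^2$, we write $\sys(L)$ for the Euclidean length of a shortest nonzero vector of $L$.

\begin{theorem}\label{thm:kahler}
Let $X$ be a closed K\"ahler manifold whose Albanese map is finite. There is a surjective homomorphism $\phi:\pi_1(X)\to\Z^2$ with the following property. For every local system $E$ of free abelian groups of finite rank on $X$ there is a constant $C$ such that
\[
\log|\tors H_j(Y;E)|\le \frac{C\,d}{\sys(\phi(\pi_1(Y)))}
\]
for all $j$ and all connected covers $Y\to X$ of finite degree $d$.
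\end{theorem}

This also applies to suitable finite covers of the negatively curved manifolds of Stover and Toledo \cite{ST}, and to certain iterated Kodaira fibrations; see \cite[Sections 4 and 7]{LP2}. It shows that every finite cover of $X$ has a further cover of degree at most $m^2$ for which the quotient in \eqref{eq:conj} is at most $C/m$. We stress that we do \emph{not} prove \eqref{eq:conj} for all towers. In particular, towers of congruence subgroups are not covered; see Section~\ref{sec:remarks}.

The proof has a purely group theoretic version. Recall that a group is of type $\mathscr F_j$ if it has a classifying space with finite $j$-skeleton.

\begin{theorem}\label{thm:group}
Let $j\geq1$, let $G$ be a group of type $\mathscr F_{j+1}$ and let $\phi:G\to\Z^2$ be a surjective homomorphism with kernel of type $\mathscr F_j$. There is a constant $C$ such that every finite index subgroup $G'<G$ satisfies
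\[
\log|\tors H_j(G';\Z)|\le \frac{C\,[G:G']}{\sys(\phi(G'))}.
\]
\end{theorem}

We now turn to our second problem. The \emph{ergodic dimension} of a group, introduced by Gaboriau \cite{Gab}, is the analogue in measured group theory of the minimal dimension of a classifying space. We recall its definition in Section~\ref{sec:background}. All lattices in $\PU(n,1)$ have the same ergodic dimension. It is at least $n$, because their $n$-th $\ell^2$-Betti number is nonzero. The best upper bound that we know of is $2n-1$. It follows by considering non-uniform lattices, or from a general theorem of Conley, Gaboriau, Marks and Tucker-Drob on aspherical manifolds \cite{CGMT}. Applying complex Morse theory to the whole Albanese map, we close this gap.

\begin{theorem}\label{thm:erg}
Let $X$ be a closed aspherical K\"ahler manifold of complex dimension $n$ whose Albanese map is finite. Then the ergodic dimension of $\pi_1(X)$ is at most $n$. It is equal to $n$ if $\chi(X)\neq0$.
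\end{theorem}

\begin{corollary}\label{cor:erg}
Every lattice in $\PU(n,1)$ has ergodic dimension $n$. More generally, every lattice in $\PU(n_1,1)\times\dots\times\PU(n_s,1)$ has ergodic dimension $n_1+\dots+n_s$.
\end{corollary}

The lattices in Corollary~\ref{cor:erg} need not be arithmetic or cocompact.

\subsection*{Structure}
Section~\ref{sec:background} collects definitions and known results. In Section~\ref{sec:tori}, we isolate a property of maps to the two-dimensional torus and verify it in the situations of Theorems~\ref{thm:kahler} and~\ref{thm:group}. In Section~\ref{sec:torsion}, we deduce the torsion estimates from this property. In Section~\ref{sec:erg}, we prove Theorem~\ref{thm:erg} and its corollary. Section~\ref{sec:remarks} discusses the limits of the method.

\section{Torsion, ergodic dimension and Albanese maps}\label{sec:background}

\subsection{Norms and torsion}\label{sec:norms}

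Let $X$ be a finite CW-complex and let $E$ be a local system of free abelian groups of finite rank on $X$. We fix a basis of $E$ over each open cell. For every covering space $Z$ of $X$, this gives a basis of the cellular chain complex $C_*(Z;E)$, which is permuted by deck transformations. We use the associated $\ell^1$-norm. The norm of the boundary map is bounded independently of $Z$.

The following lemma is a form of an observation of Gabber; see \cite{Sou,ABFG}.

\begin{lemma}\label{lem:gabber}
Let $F$ be a free abelian group with a basis, and let $B<F$ be a subgroup of finite rank $k$ generated by vectors of norm at most $R$. Then $|\tors(F/B)|\le R^k$.
\end{lemma}

\begin{proof}
Let $B'<B$ be spanned by $k$ linearly independent generators and let $\overline B=F\cap\Q B$. The group $\tors(F/B)=\overline B/B$ is a quotient of $\overline B/B'$. The order of the latter is the greatest common divisor of the $k\times k$ minors of the matrix formed by the chosen generators. Each minor has absolute value at most $R^k$, by Hadamard's inequality.
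\end{proof}

\subsection{Ergodic dimension}

Let a countable group $\Gamma$ act freely on a standard probability space $\Omega$, preserving the measure. A \emph{complex over} $\Omega$ is a Borel family $(\Sigma_\omega)_{\omega\in\Omega}$ of countable simplicial complexes, together with a Borel action of $\Gamma$ by isomorphisms $\Sigma_\omega\to\Sigma_{\gamma\omega}$ which has a Borel fundamental domain on the space of vertices. The \emph{ergodic dimension} of $\Gamma$ is the smallest dimension of such a complex with almost every $\Sigma_\omega$ contractible, the action on $\Omega$ being allowed to vary.

\begin{theorem}[Gaboriau \cite{Gab}]\label{thm:gab}
Ergodic dimension is invariant under measure equivalence. In particular, two lattices in the same Lie group have the same ergodic dimension. Moreover, $b_i^{(2)}(\Gamma)=0$ whenever $i$ exceeds the ergodic dimension of $\Gamma$.
\end{theorem}

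\subsection{Finite Albanese maps}

Our K\"ahler manifolds are connected and of positive dimension. A map is \emph{finite} if all its fibres are finite sets. We use this hypothesis through the following two facts.

\begin{proposition}\label{prop:alb}
Let $X$ be a closed K\"ahler manifold with finite Albanese map $a:X\to A(X)$.
\begin{enumerate}
\item There is a holomorphic $1$-form on $X$ with finitely many zeros.
\item If $\omega_0$ is a K\"ahler form on $A(X)$, there is a smooth function $u:X\to\R$ such that $a^*\omega_0+dd^cu$ is a K\"ahler form.
\end{enumerate}
\end{proposition}

The first is \cite[Propositions 14 and 18]{LP1}: one pulls back a form which is nonzero on every subtorus of positive dimension. The second says that $a^*[\omega_0]$ is a K\"ahler class \cite[Proposition 3.6]{GK}. Our main examples come from the next theorem.

\begin{theorem}[Eyssidieux \cite{Eys}; see also {\cite[Theorem 24]{LP1}}]\label{thm:eys}
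Let $\Gamma<\PU(n,1)$ be a torsion-free cocompact arithmetic lattice with $b_1(\Gamma)>0$. Then $\Gamma\backslash\mathbb B^n_\C$ has a finite cover whose Albanese map is an immersion, and in particular is finite.
\end{theorem}

The arithmetic lattices \emph{of the simplest type} are those defined by Hermitian forms over CM fields. Cocompact ones exist for every $n$, and they have finite index subgroups with positive first Betti number by a theorem of Kazhdan \cite{Kaz}.

\section{Maps to the two-dimensional torus}\label{sec:tori}

We give $\R^2$ the cell structure defined by the tiling by unit squares with vertex set $\Z^2$.

\begin{definition}\label{def:fibred}
Let $X$ be a finite connected CW-complex, let $\phi:\pi_1(X)\to\Z^2$ be surjective and let $\widehat X$ be the cover associated with $\ker(\phi)$. We call $(X,\phi)$ \emph{$j$-fibred} if one can assign to each open cell $\sigma$ of $\widehat X$ an open cell $c(\sigma)$ of $\R^2$, in a $\Z^2$-equivariant way, so that the following hold.
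\begin{enumerate}
\item For every subcomplex $A\subset\R^2$, the cells $\sigma$ with $c(\sigma)\subset A$ form a subcomplex $\widehat X_A$.
\item The pair $(\widehat X_Q,\widehat X_A)$ is $j$-connected if $Q$ is a closed edge and $A$ is one of its endpoints, or if $Q$ is a closed square and $A$ is the union of two adjacent sides.
\end{enumerate}
\end{definition}

Note that $\widehat X_A$ is finite when $A$ is finite.

\subsection{From holomorphic $1$-forms}

The next proposition is a geometric version of \cite[Theorem 1.2]{LP2}. The perturbations in its proof are those of \cite[Sections 5.1 and 8]{LP2}, applied to the real and imaginary parts of a form simultaneously.

\begin{proposition}\label{prop:lefschetz}
Let $X$ be a closed K\"ahler manifold of complex dimension $n$ with finite Albanese map. Then $(X,\phi)$ is $(n-1)$-fibred for some triangulation of $X$ and some $\phi$.
\end{proposition}

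\begin{proof}
Let $\alpha$ be a holomorphic $1$-form with finitely many zeros. It is closed, and the classes of ${\rm Re}\,\alpha$ and ${\rm Im}\,\alpha$ are linearly independent by Hodge theory. At every point which is not a zero, $\alpha$ is a surjective real linear map to $\C$. This is an open condition.

Choose disjoint coordinate balls around the zeros. In each of them add to $\alpha$ a form $d(\tau\lambda)$, where $\tau$ is a cut-off function equal to $1$ on a smaller ball and $\lambda$ is a small generic complex linear function. The resulting closed form is holomorphic with nondegenerate zeros on the smaller balls, and is surjective at all other points.

Next, choose closed real $1$-forms which represent a basis of $H^1(X;\R)$ and vanish on the balls. Adding a small complex linear combination of them, we obtain a closed form $\beta$ with the same properties whose periods lie in $\Q(i)$ and still span $\C$ over $\R$. These periods form a lattice, which we identify with $\Z^2$ by a real linear isomorphism $\C\to\R^2$. Let $\phi$ be the period homomorphism.

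A primitive of $\beta$ is a proper equivariant map $f:\widehat X\to\R^2$. It has finitely many orbits of critical points, and near each of them it is given in suitable coordinates by $z_1^2+\dots+z_n^2$. After adding a constant, no critical value lies on the $1$-skeleton of $\R^2$. The preimages of the horizontal and vertical lines of the tiling then descend to two transverse hypersurfaces of $X$. We triangulate $X$ so that they are subcomplexes, and let $c(\sigma)$ be the open cell containing $f(\sigma)$. Thus $\widehat X_A=f^{-1}(A)$.

By Ehresmann's theorem, $f$ is a trivial bundle over every contractible subgraph of the $1$-skeleton. The preimage of a square is obtained from a regular fibre, up to homotopy, by attaching one $n$-cell for each critical point. This is the basic fact of Lefschetz theory \cite[\S5]{Lam}, whose proof uses only Ehresmann's theorem and the local model. Condition (2) follows.
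\end{proof}

\subsection{From finiteness properties}

\begin{proposition}\label{prop:model}
Let $G$ and $\phi$ be as in Theorem~\ref{thm:group}. There is a finite CW-complex $X$ with fundamental group $G$ and $j$-connected universal cover, such that $(X,\phi)$ is $j$-fibred.
\end{proposition}

\begin{proof}
Let $K$ be a classifying space for $N=\ker(\phi)$ with finite $j$-skeleton. The group $N'=\phi^{-1}(\Z\times0)$ has a classifying space $K'$ which is the mapping torus of a cellular homotopy equivalence of $K$. Its infinite cyclic cover $\widehat K'$ is a union of mapping cylinders $B_i$, $i\in\Z$, where $B_i$ joins two copies $K_i$ and $K_{i+1}$ of $K$. The inclusions of $K_i$ and $B_i$ in $\widehat K'$ are homotopy equivalences.

Conjugation by an element of $\phi^{-1}(0,1)$ is induced by a homotopy equivalence $w$ of $K'$. Since it acts trivially on $N'/N$, a lift $\widehat w$ to $\widehat K'$ commutes with the deck transformations. We homotope $w$ so that $\widehat w$ maps $K_0$ cellularly to $K_0$, and then, relative to $K$, so that it maps $B_0$ cellularly to $B_0$.

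The mapping torus $X'$ of $w$ is a classifying space for $G$ with finite $j$-skeleton. Each cell of its $\Z^2$-cover is the product of a cell of $K$ and a cell of $\R^2$, and this defines $c$. Condition (1) holds by the choice of $w$. The inclusions in condition (2) are homotopy equivalences, since the spaces involved are built from mapping cylinders of homotopy equivalences.

For each of the eight translation classes of pairs $(Q,A)$, choose a deformation of the finite $j$-skeleton of $\widehat X'_Q$ into $\widehat X'_A$ which is stationary on the points of $\widehat X'_A$. The images in $X'$ of these deformations are compact. Moreover, since $G$ is of type $\mathscr F_{j+1}$, adding finitely many cells of $X'$ to its $j$-skeleton gives a complex with fundamental group $G$ and $j$-connected universal cover. Any finite subcomplex $X\subset X'$ containing this complex and these images has the required properties.
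\end{proof}

\section{Torsion in finite covers}\label{sec:torsion}

In this section we prove the following result.

\begin{theorem}\label{thm:main}
Let $(X,\phi)$ be $j$-fibred and let $E$ be as in Section~\ref{sec:norms}. There is a constant $C$ such that every connected cover $Y\to X$ of finite degree $d$ satisfies
\[
\log|\tors H_j(Y;E)|\le \frac{C\,d}{\sys(\phi(\pi_1(Y)))}.
\]
\end{theorem}

As in the rebuilding method of Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG}, we trade the number of cells against the norm of the boundary map. In that work the norms grow polynomially. Here they grow exponentially with the \emph{diameter} of a large torus, while the number of cells is divided by its \emph{area}. In dimension two, this is still a gain.

We fix $Y$ and omit $E$ from the notation. The letter $C$ denotes various constants which do not depend on $Y$. Let $L=\phi(\pi_1(Y))$ and $m=\sys(L)$. Let $\widehat Y$ be the cover associated with $\pi_1(Y)\cap\ker(\phi)$. The group $L$ acts freely on $\widehat Y$ with quotient $Y$, and $\widehat Y\to\widehat X$ is an $L$-equivariant cover of degree $q=d/[\Z^2:L]$. We write $\widehat Y_A$ for the preimage of $\widehat X_A$.

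Choose a reduced basis $s,t$ of $L$. Thus $|s|=m\le|t|=:\ell$ and the angle between $s$ and $t$ lies in $[\pi/3,2\pi/3]$. It follows that $[\Z^2:L]\geq m\ell/2$, so that
\begin{equation}\label{eq:area}
q\ell\le 2d/m.
\end{equation}

\subsection{Contracting onto a fibre}

For $k\geq0$, let $P_k\subset\R^2$ be the union of the closed cells all of whose vertices have $\ell^1$-norm at most $k$. In particular $P_0=\{0\}$.

\begin{lemma}\label{lem:contract}
There is a homomorphism $h:C_*(\widehat Y)\to C_{*+1}(\widehat Y)$ such that, with $r=1-\partial h-h\partial$:
\begin{enumerate}
\item $r$ maps $C_p(\widehat Y)$ into $C_p(\widehat Y_{P_0})$ for $p\le j$;
\item for every $k$, the maps $h$ and $r$ preserve $C_*(\widehat Y_{P_k})$ and have norm at most $C^{k+1}$ on it.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\Z$, let $I_x$ be the segment between $x$ and $x-{\rm sign}(x)$, with $I_0=\{0\}$. For $v=(x,y)\in\Z^2\setminus\{0\}$, let $Q_v=I_x\times I_y$ and let $A_v$ be the union of the closed faces of $Q_v$ which do not contain $v$. Then $(Q_v,A_v)$ is a pair as in Definition~\ref{def:fibred}. Every cell of $\R^2$ has a unique vertex of largest norm, and $Q_v\setminus A_v$ is the union of the open cells for which this vertex is $v$. Hence $P_k\setminus P_{k-1}$ is the disjoint union of the sets $Q_v\setminus A_v$ with $\|v\|_1=k$, and $A_v\subset P_{k-1}$ for these $v$.

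Since $(\widehat X_{Q_v},\widehat X_{A_v})$ is $j$-connected, there is a cellular homotopy, relative to $\widehat X_{A_v}$, from the identity of $\widehat X_{Q_v}$ to a map which sends the $j$-skeleton into $\widehat X_{A_v}$. We choose one for each of the eight translation classes of pairs and lift it to $\widehat Y_{Q_v}$. We obtain a chain homotopy which vanishes on $C_*(\widehat Y_{A_v})$. It is induced by one of eight finite matrices whose entries are integral combinations of homotopy classes of paths, so its norm is at most $C$.

For each $k\geq 1$, these chain homotopies assemble into a map $h_k$ of norm at most $C$ on $C_*(\widehat Y_{P_k})$, which vanishes on $C_*(\widehat Y_{P_{k-1}})$. The chain map $r_k=1-\partial h_k-h_k\partial$ takes values in $C_*(\widehat Y_{P_{k-1}})$ in degrees at most $j$.

Set $h=0$ in degrees greater than $j$ and on $C_*(\widehat Y_{P_0})$. For $z\in C_p(\widehat Y_{P_k})$ with $p\le j$, define inductively
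\[
h(z)=h_k(z)+h(r_kz).
\]
This agrees with the previous definition if $z$ lies over $P_{k-1}$. As $r_k$ commutes with $\partial$, we have $r(z)=r(r_kz)$. Both assertions follow by induction on $k$.
\end{proof}

\subsection{A Koszul complex}

We now compute the homology of $Y$ from the chains of $\widehat Y$. Let $e_1,e_2$ be the standard basis of $\Z^2$ and put
\[
T_{p,i}=C_p(\widehat Y)\otimes\textstyle\bigwedge^i\Z^2\qquad(0\le i\le2).
\]
Define $\delta:T_{p,i}\to T_{p,i-1}$ by
\begin{gather*}
\delta(z\otimes e_1)=(-1)^p(s-1)z,\qquad \delta(z\otimes e_2)=(-1)^p(t-1)z,\\
\delta(z\otimes e_1\wedge e_2)=(-1)^p\big((s-1)z\otimes e_2-(t-1)z\otimes e_1\big),
\end{gather*}
where $s$ and $t$ act as deck transformations. Let $T$ be the total complex, with differential $\Delta=\partial\otimes1+\delta$. The covering map induces a chain map $T\to C_*(Y)$, which is zero on $T_{p,i}$ for $i>0$.

We also need a finitely generated version of $T$. Let $\Pi=\{xs+yt:|x|,|y|\le2\}$, let $P$ be the union of the closed cells of $\R^2$ contained in $\Pi$, and let $U=\widehat Y_P$. Let $T'\subset T$ be the subcomplex given by
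\begin{align*}
T'_{p,2}&=C_p(U)\otimes e_1\wedge e_2,\\
T'_{p,1}&=C_p(U\cup tU)\otimes e_1\ \oplus\ C_p(U\cup sU)\otimes e_2,\\
T'_{p,0}&=C_p(U\cup sU\cup tU\cup stU).
\end{align*}

\begin{lemma}\label{lem:koszul}
The maps $T'\to T\to C_*(Y)$ induce isomorphisms in homology.
\end{lemma}

\begin{proof}
The complex $(T_{p,*},\delta)$ is a direct sum indexed by the $p$-cells $\sigma$ of $Y$. Choose a lift of $\sigma$ and use the basis $s,t$ to identify the set of all its lifts with $\Z^2$. Up to sign, the corresponding summand is then the cellular chain complex of the plane, with coefficients in the fibre of $E$ over $\sigma$.

The lifts of $\sigma$ which lie in $U$ correspond to the $L$-translates of a fixed closed cell which lie in $\Pi$. They are indexed by a product of two intervals of integers. These intervals are non-empty: the coordinates $x,y$ with respect to the reduced basis are $2/\sqrt3$-Lipschitz, so they vary by less than $2$ on a cell. Hence the corresponding summand of $(T'_{p,*},\delta)$ is the chain complex of a non-empty rectangle.

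Thus $(T_{p,*},\delta)$ and $(T'_{p,*},\delta)$ are both resolutions of $C_p(Y)$. Filtering by $p$, we see that $T\to C_*(Y)$ and $T'\to C_*(Y)$ induce isomorphisms in homology, and the lemma follows.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H=h\otimes1$ and consider the chain map
\[
g=1-\Delta H-H\Delta=\rho+\nu,\qquad\text{where }\rho=r\otimes1\text{ and }\nu=-(\delta H+H\delta).
\]
It is chain homotopic to the identity of $T$. The map $\nu$ sends $T_{p,i}$ to $T_{p+1,i-1}$, so that $\nu^3=0$. Therefore
\[
g^3=\rho g^2+\nu\rho g+\nu^2\rho.
\]
The complex $\widehat Y_{P_0}$ has at most $Cq$ cells. By Lemma~\ref{lem:contract}(1), the restriction of $\rho$ to $T_j$ has rank at most $Cq$. Up to a factor $3$, the same then holds for $g^3$. In particular, the subgroup
\[
B=g^3\Delta(T'_{j+1})<T_j
\]
has rank at most $Cq$.

Each basis vector of $T'_{j+1}$ lies over $P_k$ for some $k\le C\ell$. The map $\delta$ has norm at most $4$ and increases $k$ by at most $2\ell$, while $\partial$ and $H$ do not increase $k$. The map $g^3\Delta$ is a sum of boundedly many products of boundedly many of these maps. By Lemma~\ref{lem:contract}(2), the group $B$ is therefore generated by vectors of norm at most $e^{C\ell}$. Lemma~\ref{lem:gabber} and \eqref{eq:area} give
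\[
\log|\tors(T_j/B)|\le Cq\ell\le Cd/m.
\]

Finally, $z\mapsto g^3z$ induces a homomorphism $H_j(T')\to T_j/B$, which we claim is injective. Suppose that $z\in T'_j$ is a cycle with $g^3z=g^3\Delta z'$ for some $z'\in T'_{j+1}$. Then $g^3z$ is a boundary in $T$. Since $g^3$ is homotopic to the identity, so is $z$. By Lemma~\ref{lem:koszul}, $z$ is a boundary in $T'$. Hence $\tors H_j(Y)\cong\tors H_j(T')$ embeds in $\tors(T_j/B)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kahler}]
Let $n=\dim_\C X$ and take $\phi$ from Proposition~\ref{prop:lefschetz}. For $j\le n-1$ the estimate is Theorem~\ref{thm:main}. For $j\geq n$, Poincar\'e duality and the universal coefficient theorem give
\[
\tors H_j(Y;E)\cong\tors H^{2n-j}(Y;E)\cong\tors H_{2n-j-1}(Y;E^*),
\]
where $E^*$ is the dual local system. Since $2n-j-1\le n-1$, the first case applies.
\end{proof}

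\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
By Theorem~\ref{thm:eys}, some finite index subgroup of $\Gamma$ is the fundamental group of a ball quotient $X$ with finite Albanese map. Let $\phi$ and $C$ be given by Theorem~\ref{thm:kahler}. Choose an integer $m>C/\varepsilon$ and set $\Gamma_\varepsilon=\phi^{-1}(m\Z^2)$. Every finite index subgroup $\Gamma'<\Gamma_\varepsilon$ satisfies $\sys(\phi(\Gamma'))\geq m$. Since $X$ is aspherical, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Let $X$ be given by Proposition~\ref{prop:model} and let $Y$ be the cover associated with $G'$. Its universal cover is $j$-connected, so $H_j(Y;\Z)\cong H_j(G';\Z)$. We conclude by Theorem~\ref{thm:main}.
\end{proof}

\section{Ergodic dimension from the Albanese map}\label{sec:erg}

Let $X$ be as in Theorem~\ref{thm:erg} and let $\Gamma=\pi_1(X)$. We shall exhaust the universal cover $\widetilde X$ by a random increasing sequence of periodic domains, each of which is obtained from the previous one by attaching handles of index at most $n$. The bound on the indices goes back to Andreotti and Frankel \cite{AF}, and its relative form to Andreotti and Narasimhan \cite{AN}. The use of nested boxes is inspired by the construction of translation-invariant random entire functions by Weiss \cite{Wei}. Functions supported on strips, similar to those below, appear in that context in \cite{BGLS}.

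Write $A(X)=V/\Lambda$, and choose real linear coordinates $x_1,\dots,x_b$ on the complex vector space $V$ in which $\Lambda=\Z^b$. In this section $\widehat X$ denotes the cover associated with the kernel of the surjection $a_*:\Gamma\to\Lambda$. The Albanese map lifts to a proper $\Lambda$-equivariant holomorphic map $\widehat a:\widehat X\to V$.

For $k\geq0$ we choose inductively a smooth function $\rho_k:V\to\R$ with positive definite Hessian such that:
\begin{enumerate}
\item $D_k=\{\rho_k\le0\}$ is contained in the open box $(0,2^k)^b$;
\item $\rho_k<0$ on $[\frac14,2^k-\frac14]^b$ and, if $k\geq1$, on the translates of $D_{k-1}$ by $2^{k-1}\{0,1\}^b$;
\item $0$ is a regular value of $\rho_k\circ\widehat a$.
\end{enumerate}
For instance, with $y_i=2^{1-k}x_i-1$, one can take $\sum_i(y_i^{2p}+\varepsilon y_i^2)-c_0$, where $p$ is large, $\varepsilon>0$ is small and $c_0\in(\frac12,1)$ is provided by Sard's theorem. Then $M_k=\widehat a^{-1}(D_k)$ is a compact manifold with boundary. For $k\geq1$, its interior contains the disjoint union $M'_k$ of $2^b$ translates of $M_{k-1}$.

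\subsection{A plurisubharmonic Morse function}

\begin{proposition}\label{prop:handles}
For $k\geq1$, the manifold $M_k$ is obtained from $M'_k$ by attaching finitely many handles of index at most $n$. The same holds for $k=0$ with $M'_0=\emptyset$.
\end{proposition}

\begin{proof}
Assume first that $k\geq1$. The hyperplanes $\{x_i=2^{k-1}\}$, which we call walls, cut $(0,2^k)^b$ into $2^b$ open boxes $O_\mu$. Each of them contains a translate $D^\mu=\{\rho^\mu\le0\}$ of $D_{k-1}$, where $\rho^\mu$ is the corresponding translate of $\rho_{k-1}$.

Let $\lambda_i$ be a complex affine function on $V$ with real part $x_i-2^{k-1}$. Choose $\eta>0$ so that the slabs $\{|{\rm Re}\,\lambda_i|\le\eta\}$ miss all the $D^\mu$. Fix a smooth convex function $\kappa$ on $\R$ which is zero on $(-\infty,0]$ and positive on $(0,\infty)$. Define
\[
\sigma_i=\kappa\big({\rm Re}\,\exp(\sqrt{-1}\,\pi\lambda_i/2\eta)\big)
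\]
on the $i$-th slab and $\sigma_i=0$ elsewhere. The argument of $\kappa$ is pluriharmonic, positive inside the slab and negative just outside it. Thus $\sigma_i$ is smooth and plurisubharmonic on $V$, and it is positive on the $i$-th wall. Fix a Hermitian norm on $V$. For $\varepsilon>0$ small and $R$ large, the strictly plurisubharmonic function
\[
\theta(z)=R\sum_i\sigma_i(z)+\varepsilon|z|^2-1
\]
is less than $-\frac12$ on every $D^\mu$, and is greater than $1+\max_\mu\max_{D_k}\rho^\mu$ on the intersection of $D_k$ with the walls.

We glue these functions using a regularised maximum $\rmax$; see \cite[Lemma I.5.18]{Dem}. This operation preserves smooth strictly plurisubharmonic functions. It can be chosen so that $\max\le\rmax\le\max+\frac18$, with $\rmax=\max$ when the two arguments differ by at least $\frac14$.

Let $\psi_1=\rmax(\rho^\mu,\theta)$ on $D_k\cap O_\mu$. Near the walls this equals $\theta$, so $\psi_1$ extends to a smooth strictly plurisubharmonic function on $D_k$. It equals $\rho^\mu$ near $\partial D^\mu$, and it is positive outside the $D^\mu$. Choose $c>1+\max_{D_k}\psi_1$, and then $R'$ so large that $R'\rho_k+c<-1$ on every $D^\mu$. The function
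\[
\psi=\rmax(\psi_1,R'\rho_k+c)
\]
is strictly plurisubharmonic on $D_k$. It equals $\rho^\mu$ near $\partial D^\mu$ and $R'\rho_k+c$ near $\partial D_k$, and it takes values in $(0,c)$ in between.

Consider $\psi\circ\widehat a$ on the compact cobordism $N=M_k\setminus{\rm int}\,M'_k$. Its level sets at $0$ and $c$ are $\partial M'_k$ and $\partial M_k$, and they are regular by condition (3). Let $u$ be the lift to $\widehat X$ of the function in Proposition~\ref{prop:alb}(2). On $D_k$, the form $dd^c\psi$ dominates a positive multiple of $\omega_0$. Hence $\psi\circ\widehat a+\varepsilon'u$ is strictly plurisubharmonic on $N$ for all small $\varepsilon'>0$.

Let $\tau$ be a cut-off function which vanishes near $\partial N$ and equals $1$ near the critical set of $\psi\circ\widehat a$. For small $\varepsilon'$, all critical points of $\psi\circ\widehat a+\varepsilon'\tau u$ lie in the interior of $\{\tau=1\}$. A further $C^2$-small perturbation, supported away from $\partial N$, gives a Morse function $N\to[0,c]$ which is strictly plurisubharmonic near its critical points. At such a point, a subspace on which the Hessian is negative definite contains no complex line, and so has real dimension at most $n$. This proves the proposition for $k\geq1$. For $k=0$, apply the same perturbation to $\rho_0\circ\widehat a$ on $M_0$.
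\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
Let $\Gamma_k=a_*^{-1}(2^k\Lambda)$ and let $W_k\subset\widetilde X$ be the preimage of $D_k+2^k\Lambda$. Then $W_k$ is $\Gamma_k$-invariant and contains $W_{k-1}$ in its interior. Moreover,
\[
(\Gamma_k\backslash W_k,\ \Gamma_k\backslash W_{k-1})=(M_k,M'_k).
\]

We construct simplicial complexes $K_0\subset K_1\subset\cdots$ of dimension at most $n$, with a free action of $\Gamma_k$ on $K_k$ and a $\Gamma_k$-equivariant map $f_k:K_k\to W_k$ which is a homotopy equivalence. The inclusion $K_{k-1}\subset K_k$ will be $\Gamma_k$-equivariant, $f_k$ will extend $f_{k-1}$, and $\Gamma_k\backslash K_k$ will be a finite simplicial complex.

Start from $K_{-1}=\emptyset$ and suppose that $K_{k-1}$ has been constructed. Then $f_{k-1}$ induces a homotopy equivalence $\Gamma_k\backslash K_{k-1}\to M'_k$. By Proposition~\ref{prop:handles}, it extends to a homotopy equivalence onto $M_k$ after finitely many cells of dimension at most $n$ have been attached to its source. Using simplicial approximation and simplicial mapping cylinders, as in the proof of \cite[Theorem 2C.5]{Hat}, this can be done simplicially and without subdividing $\Gamma_k\backslash K_{k-1}$. Pulling back the covering $W_k\to M_k$ gives $K_k$ and $f_k$.

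Let $\Omega_0$ be any free probability measure preserving action of $\Gamma$, and let
\[
\Omega=\Omega_0\times\varprojlim\Gamma/\Gamma_k,
\]
with the Haar measure on the second factor and the diagonal action. Suppose that the second coordinate of $\omega\in\Omega$ is $(\gamma_k\Gamma_k)_k$. Let $\Sigma_{\omega,k}$ be the copy of $K_k$ in $\Gamma\times_{\Gamma_k}K_k$ which lies over the coset $\gamma_k\Gamma_k$. Since $\gamma_k\Gamma_{k-1}=\gamma_{k-1}\Gamma_{k-1}$, the formula $[\gamma_k,x]\mapsto[\gamma_k,x]$ defines an inclusion $\Sigma_{\omega,k-1}\subset\Sigma_{\omega,k}$, which is independent of the representative $\gamma_k$. Set
\[
\Sigma_\omega=\bigcup_k\Sigma_{\omega,k}.
\]
This is a Borel family, because $\Sigma_{\omega,k}$ depends only on the image of $\omega$ in the finite set $\Gamma/\Gamma_k$. The group $\Gamma$ acts on it by left multiplication. The maps $[\gamma_k,x]\mapsto\gamma_kf_k(x)$ assemble into an equivariant family of maps $\Sigma_\omega\to\widetilde X$. The preimage of a Borel fundamental domain in $\widetilde X$ is a Borel fundamental domain for the action on vertices. We have thus built a complex over $\Omega$ of dimension at most $n$.

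Let $S\subset\widetilde X$ be compact. The class of $a_*(\gamma_k)$ is uniformly distributed in $\Lambda/2^k\Lambda$. By condition (2), the probability that $S$ is not contained in $\gamma_kW_k$ is therefore $O(2^{-k})$. The sets $\gamma_kW_k$ increase with $k$, so almost surely every compact subset of $\widetilde X$ lies in one of them. Each map $\Sigma_{\omega,k}\to\gamma_kW_k$ is a homotopy equivalence. Hence $\Sigma_\omega\to\widetilde X$ is almost surely a weak homotopy equivalence, and $\Sigma_\omega$ is almost surely contractible. This proves the upper bound.

By Theorem~\ref{thm:gab}, we deduce that $b_i^{(2)}(\Gamma)=0$ for $i>n$, and by Poincar\'e duality also for $i<n$. Thus $b_n^{(2)}(\Gamma)=|\chi(X)|$. If this is nonzero, then Theorem~\ref{thm:gab} shows that the ergodic dimension is at least $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:erg}]
By Theorem~\ref{thm:eys} and the remark following it, there are closed ball quotients $X_i$ of dimension $n_i$ with finite Albanese map. Their product is aspherical, has finite Albanese map and has nonzero Euler characteristic. Its fundamental group is a lattice in $\prod_i\PU(n_i,1)$, and it has ergodic dimension $\sum_in_i$ by Theorem~\ref{thm:erg}. By Theorem~\ref{thm:gab}, so does every other lattice in this group.
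\end{proof}

\section{Further remarks}\label{sec:remarks}

The rank of the quotient in Theorem~\ref{thm:group} cannot be lowered, and the estimate is sharp. Let $A\in{\rm SL}_2(\Z)$ be hyperbolic and let $S=\Z^2\rtimes_A\Z$. The preimage of $m\Z$ in $S$ has index $m$, and the torsion in its first homology has order $|\det(A^m-1)|$, which is exponential in $m$. So a homomorphism onto $\Z$ does not give subexponential growth, even if its kernel has a finite classifying space. In $S\times\Z$, the preimage of $m\Z^2$ has index $m^2$ and the same torsion. This matches the bound of Theorem~\ref{thm:group} up to a constant factor.

Theorem~\ref{thm:kahler} proves \eqref{eq:conj} for every tower such that $\bigcap_i\phi(\pi_1(X_i))=\{0\}$. Towers of congruence subgroups of an arithmetic lattice in ${\rm SU}(n,1)$ do not satisfy this condition: the congruence completion has finite abelianisation, so their images in $\Z^2$ have bounded index. The conjecture of Bergeron and Venkatesh therefore remains open for these lattices. In the same way, the proof of Theorem~\ref{thm:erg} uses an action with an infinite abelian profinite factor. This suggests the following question.

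\begin{question}
Let $\Gamma$ be a lattice in $\PU(n,1)$ with $n\geq2$. Does every free probability measure preserving action of $\Gamma$ carry a contractible complex of dimension $n$?
\end{question}

\end{document}
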